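\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{times}

\theoremstyle{definition}
\newtheorem*{df}{Definition}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{thm}{Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Higher rank lattices that are not virtually diffuse]{Higher rank lattices without diffuse subgroups of finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no finite index subgroup of $\SL_n(\Z)$, $n\geqslant 4$, is diffuse in the sense of Bowditch, and that no irreducible cocompact lattice in $\PSL_2(\R)\times\PSL_2(\R)$ is diffuse. In particular, a finitely generated linear group of characteristic zero need not be virtually diffuse. The proof lifts a few fixed elements to many places along a flat, where they behave as independent letters, and uses measure rigidity to find places at which both a letter and its inverse shorten a given element.
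\end{abstract}

\maketitle

Bowditch \cite{Bow} introduced diffuse groups as a geometric source of unique products, and hence of groups satisfying Kaplansky's conjectures on units and zero divisors. A \emph{ravel} in a group is a non-empty finite subset $X$ such that for every $x\in X$ there is $g\neq1$ with $gx\in X$ and $g^{-1}x\in X$. A group is \emph{diffuse} if it contains no ravel; this agrees with the original definition by \cite{LWM}. Left-orderable groups are diffuse, and diffuse groups have the unique product property. In negative curvature one can often gain diffuseness by passing to a subgroup of finite index. For residually finite hyperbolic groups this goes back to Delzant \cite{Del} and Bowditch, and Kionke--Raimbault \cite{KR} extended it to non-uniform lattices in rank one, such as those of $\SO(n,1)$. These results leave the question whether lattices of higher rank, and more generally all finitely generated linear groups of characteristic zero, are virtually diffuse. We answer it in the negative.

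As far as we know, virtual diffuseness had not been decided for any irreducible lattice of higher rank. Left-orderability is understood. Witte \cite{Wit} excluded it for the finite index subgroups of $\SL_n(\Z)$, $n\geqslant3$, and Deroin--Hurtado \cite{DH} for all irreducible lattices in higher rank semisimple Lie groups with finite centre. This does not settle the question, since Dunfield \cite[Appendix]{KR} found a diffuse group that is not left-orderable. Ravels in subgroups of finite index were known in groups built for the purpose. Gruber--Martin--Steenbock \cite{GMS} constructed torsion-free hyperbolic groups in which unique products fail in all subgroups up to a prescribed index, and Bengi--Wise \cite{BW} constructed residually finite groups that do not virtually have unique products. Our result is the following.

\begin{thm}
Let $\Gamma$ be one of the following groups:
\begin{enumerate}
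\item an irreducible cocompact lattice in $\PSL_2(\R)\times\PSL_2(\R)$;
\item $\SL_n(\Z)$, where $n\geqslant4$.
\end{enumerate}
Then every subgroup of finite index in $\Gamma$ contains a ravel. Thus $\Gamma$ is not virtually diffuse.
\end{thm}

This strengthens the theorems of Witte and Deroin--Hurtado for these groups, and the proof uses neither. Irreducibility is necessary, since a product of two orientable surface groups is left-orderable. We do not treat $\SL_3(\Z)$ or general lattices of higher rank, and we do not decide whether the groups in the theorem virtually have unique products.

In \cite{GMS}, a configuration made of high powers is lifted to a cover and, following Comerford \cite{Com}, each lift of a letter is regarded as a new letter. We also lift letters, in the universal cover, along a flat, and make them independent by ping-pong. The lifted letters produce many elements at a small cost in length. Lindenstrauss' measure classification \cite{Lin} then shows that almost all of these elements can be shortened, and the gain exceeds the cost. The use of measure rigidity to bound an exceptional set follows Einsiedler--Katok--Lindenstrauss \cite{EKL}.

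\section{Lifting letters along a flat}

Let $G=\PSL_2(\R)\times\PSL_2(\R)$ and $K=\mathrm{PSO}(2)\times\mathrm{PSO}(2)$. Fix an irreducible cocompact lattice $\Gamma\leqslant G$. It meets each factor trivially and projects densely to each factor.

The entries $b_{ij}$ of $b\in\PSL_2(\R)$ are defined up to a common sign. With the operator norm, $d(b):=2\log\|b\|$ is the distance by which $b$ moves the point $i$ of the upper half-plane. Put $a_\tau=\operatorname{diag}(e^{\tau/2},e^{-\tau/2})$ and $a(s,t)=(a_s,a_t)$, and let $A=\{a(s,t):s,t\in\R\}$. For $y=(y_1,y_2)\in G$, set
$$d_i(y)=d(y_i),\qquad |y|=d_1(y)+d_2(y),\qquad \ell(y)=\max\bigl\{|y|,\tfrac32d_1(y),\tfrac32d_2(y)\bigr\}.$$
These functions are subadditive and invariant under inversion. A product of two hyperbolic discs of radius $\rho$ contains the image of the base point under at most $Ce^{2\rho}$ elements of $\Gamma$. Here and below, $C$ denotes a constant, not always the same, depending only on $\Gamma$ and, once it has been introduced, on the number $M$ of Proposition \ref{short}.

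For each $y\in\Gamma$, fix $\kappa_y\in K$ with $y\in\kappa_y\,a(d_1(y),d_2(y))K$, and let
$$Q_y=[0,d_1(y)]\times[0,d_2(y)].$$
The points $\kappa_ya(p)$, $p\in Q_y$, trace out a flat rectangle joining $1$ to $y$.

\begin{df}
Let $y,g\in\Gamma$ with $g\neq1$, and let $p\in Q_y$. Write $\kappa_ya(p)=uh$ with $u\in\Gamma$ and $h\in G$. We call $\gamma=ugu^{-1}$ a \emph{lift of $g$ at $p$}, and $h^{-1}gh$ its \emph{local form}. If $\gamma_1,\dots,\gamma_k$ are lifts, the elements $\gamma_1^{\sigma_1}\cdots\gamma_k^{\sigma_k}y$ with $\sigma_j=\pm1$ are the \emph{modifications} of $y$ by them.
\end{df}

Suppose that $\gamma_j$ is a lift at $p_j$ with local form $b_j$. Then $\kappa_y^{-1}\gamma_j\kappa_y=a(p_j)b_ja(-p_j)$. With $p_0=(0,0)$ and $p_{k+1}=(d_1(y),d_2(y))$, it follows that
\begin{equation}\label{product}
\gamma_1^{\sigma_1}\cdots\gamma_k^{\sigma_k}y\in K\,a(p_1-p_0)\,b_1^{\sigma_1}\,a(p_2-p_1)\cdots b_k^{\sigma_k}\,a(p_{k+1}-p_k)\,K.
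\end{equation}

We first show that lifts at different places can be made independent.

\begin{prop}\label{free}
There are $L,W_0\geqslant1$ with the following property. For every $y\in\Gamma$ and $n=\lfloor\ell(y)/(2W_0)\rfloor$, there are $\gamma_1,\dots,\gamma_n\in\Gamma$ which form a basis of a free subgroup and satisfy
$$\ell(\gamma_{j_1}^{\sigma_1}\cdots\gamma_{j_k}^{\sigma_k}y)\leqslant\ell(y)+Lk$$
for all $j_1<\dots<j_k$ and all signs.
\end{prop}

\begin{proof}
By symmetry, assume that $d_1(y)\geqslant d_2(y)$, so that $d_1(y)\geqslant\ell(y)/2$. Let $G$ act on the circle $\R\cup\{\infty\}$ through its first factor. Take three elements of $\Gamma$ that act hyperbolically with disjoint sets of fixed points. High powers $f_1,f_2,f_3$ of them admit disjoint compact sets $D_1,D_2,D_3$ such that every non-zero power of $f_i$ maps the complement of $D_i$ into $D_i$.

Choose a compact set $F$ with $G=\Gamma F$. For $h\in F$, the mutual distances of the three sets $h^{-1}D_i$ are bounded below independently of $h$. One of the three therefore stays uniformly away from both $0$ and $\infty$. In other words, there is $B>1$ such that for every $h\in F$, some $h^{-1}D_i$ lies in $\{\xi\in\R:B^{-1}\leqslant|\xi|\leqslant B\}$. Fix $W_0\geqslant 1$ with $e^{W_0}>B^2$.

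For $1\leqslant j\leqslant n$, write $\kappa_ya(jW_0,0)=u_jh_j$ with $u_j\in\Gamma$ and $h_j\in F$. Choose $i$ as above for $h_j$, and let $\gamma_j=u_jf_iu_j^{-1}$. Every non-zero power of $\kappa_y^{-1}\gamma_j\kappa_y$ maps the complement of
$$\{\xi\in\R:e^{jW_0}B^{-1}\leqslant|\xi|\leqslant e^{jW_0}B\}$$
into this set. These $n$ sets are disjoint and miss $0$, so the $\gamma_j$ form a free basis by ping-pong. Their local forms lie in a compact set independent of $y$. The length estimate now follows from \eqref{product} and the subadditivity of $d_1$ and $d_2$.
\end{proof}

At special places, a lift shortens $y$ whichever sign is used. This is where we need two factors.

\begin{prop}\label{short}
For every $M\geqslant3$ there are $g\in\Gamma\setminus\{1\}$, a non-empty open set $V\subseteq\Gamma\backslash G$ and constants $W,C_1\geqslant1$ such that the following holds for all sufficiently large $k$.

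Let $y\in\Gamma$ and $p_1,\dots,p_k\in Q_y$. Suppose that $\Gamma\kappa_ya(p_j)\in V$ for all $j$, and that both coordinates of $p_{j+1}-p_j$ are at least $W$ for $1\leqslant j<k$. Then there are lifts of $g$ at $p_1,\dots,p_k$ such that every modification $z$ of $y$ by them satisfies
\begin{equation}\label{gain}
\begin{gathered}
d_1(z)\leqslant d_1(y)-(2M-1)k,\qquad |z|\leqslant|y|-(2M-2)k,\\
d_2(z)\leqslant d_2(y)+C_1k.
\end{gathered}
\end{equation}
Moreover, if $r\geqslant k$, a given $z$ with $|z|\leqslant r$ arises in this way from at most $(C_1r/k)^{2k}$ elements $y$.
\end{prop}

\begin{proof}
By density, there is $g=(g_1,g_2)\in\Gamma$ with $|\operatorname{tr}g_1|<e^{-M}$. Then $g_1\neq1$, and hence $g_2\neq1$. For $h\in G$, write $h^{-1}gh=(b,b')$. A non-trivial element of $\PSL_2(\R)$ has a conjugate with a zero in either prescribed diagonal position: use a basis consisting of a non-eigenvector and a multiple of its image. We can thus choose $h$ with $b_{11}=b'_{22}=0$. For this $h$,
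\begin{equation}\label{pattern}
|b_{11}|,\quad|b_{22}|,\quad|b_{11}b'_{11}|,\quad|b_{22}b'_{22}|\quad<\ e^{-M}.
\end{equation}
The upper right entries of $b$ and $b'$ are non-zero. A further conjugation by suitable lower unipotent matrices near the identity therefore makes all four diagonal entries non-zero, while preserving \eqref{pattern}. Let $\Omega\subseteq G$ be a non-empty relatively compact open set on whose closure both properties hold, and let $V$ be its image in $\Gamma\backslash G$. We use the lifts $\gamma_j=u_jgu_j^{-1}$ given by decompositions $\kappa_ya(p_j)=u_jh_j$ with $h_j\in\Omega$.

To estimate lengths, consider a product $T=a_{\tau_0}c_1a_{\tau_1}\cdots c_ka_{\tau_k}$, where each $c_j$ is a coordinate of $h^{-1}g^{\pm1}h$ for some $h\in\Omega$. We claim that, for suitable $W$ and large $k$,
\begin{equation}\label{length}
\Bigl|\,d(T)-\sum_j\tau_j-2\sum_j\log|(c_j)_{11}|\,\Bigr|\leqslant k
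\end{equation}
whenever $\tau_0,\tau_k\geqslant0$ and $\tau_1,\dots,\tau_{k-1}\geqslant W$. Let $\beta_+$ be an upper bound for the absolute values of the entries of all possible $c_j$, and let $\beta_->0$ be a lower bound for $|(c_j)_{11}|$. Put $\eta=\beta_-/(10\beta_+)$ and $W=2\log(1/\eta)$. If $v\neq 0$ lies in the cone $|v_2|\leqslant\eta|v_1|$, then
$$0.9\leqslant\frac{|(c_jv)_1|}{|(c_j)_{11}v_1|}\leqslant1.1\qquad\text{and}\qquad|(c_jv)_2|\leqslant\eta^{-1}|(c_jv)_1|.$$
The matrix $a_\tau$ multiplies first coordinates by $e^{\tau/2}$ and slopes by $e^{-\tau}$. Hence $a_\tau c_jv$ is again in the cone when $\tau\geqslant W$. Applying this repeatedly to the vectors $(1,0)$ and $(1,\eta)$ bounds the left side of \eqref{length} by $2k\log(10/9)+C$. This proves the claim.

We apply \eqref{length} to both coordinates of \eqref{product}. Since $(b^{-1})_{11}=b_{22}$, and likewise for $b'$, the inequalities \eqref{pattern} give \eqref{gain} for every choice of signs. Since the diagonal entries are bounded away from zero, we also get $|z|\geqslant|y|-Ck$.

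It remains to count the elements $y$ that give the same $z$. Put $u_0=1$, $u_{k+1}=y$ and $v_j=u_j^{-1}u_{j+1}$. Then
$$y=v_0v_1\cdots v_k,\qquad z=v_0g^{\sigma_1}v_1\cdots g^{\sigma_k}v_k,\qquad\sum_j|v_j|\leqslant|y|+Ck.$$
Let $w_0=1$, $w_{k+1}=z$, and $w_j=v_0g^{\sigma_1}\cdots v_{j-1}g^{\sigma_j}$ for $1\leqslant j\leqslant k$. The sequence $(w_j)$ and the signs determine $y$, and
$$\sum_{j=0}^k|w_j^{-1}w_{j+1}|\leqslant|z|+Ck.$$
For $0\leqslant j<k$, put
$$e_j=|w_j^{-1}w_{j+1}|+|w_{j+1}^{-1}z|-|w_j^{-1}z|\geqslant0.$$
The sum of the $e_j$ telescopes and is at most $Ck$. Record the integer parts of $e_j$, $d_1(w_j^{-1}w_{j+1})$ and $d_2(w_j^{-1}w_{j+1})$ for $0\leqslant j<k$. There are $\binom{N+k}{k}$ sequences of $k$ non-negative integers with sum at most $N$, so there are at most $(Cr/k)^{2k}$ possible records.

In each hyperbolic plane, the point $w_{j+1}\cdot i$ lies within $e_j/2+C$ of the geodesic from $w_j\cdot i$ to $z\cdot i$, by thinness of triangles. Its distance from $w_j\cdot i$ is recorded up to an error of $1$. Given $z$, $w_j$ and the record, it therefore lies in a specified disc of radius $e_j+C$. This leaves at most $Ce^{2e_j}$ choices for $w_{j+1}$. Each record thus accounts for at most $C^k$ sequences. Multiplying by the $2^k$ choices of signs and enlarging $C_1$ completes the proof.
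\end{proof}

\section{Lattices that are not diffuse}

We need to know that Proposition \ref{short} applies to all but very few elements. Let $m$ be the Haar probability measure on $\Gamma\backslash G$, on which $A$ acts by right translation. Put $\alpha=a(1,0)$ and $\beta=a(0,1)$. Both have entropy $1$ with respect to $m$.

\begin{prop}[{\cite[Theorem 2.1]{Lin}}]\label{rigid}
Let $\mu$ be an $A$-invariant and $A$-ergodic probability measure on $\Gamma\backslash G$. Then either $\mu=m$, or $h_\mu(\alpha)=h_\mu(\beta)=0$.\qed
\end{prop}

The cited theorem concerns discrete subgroups of $\SL_2(\R)\times\SL_2(\R)$ that meet each factor in a finite group, such as the preimage of $\Gamma$. It says that $\mu$ is either algebraic or has zero entropy for every one-parameter subgroup of $A$. To get the form above, note that the stabiliser of an algebraic measure of positive entropy contains $A$ and a root subgroup. Being unimodular, it contains a whole factor of $G$. Irreducibility then gives $\mu=m$.

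\begin{prop}\label{few}
Let $V\subseteq\Gamma\backslash G$ be open and non-empty, and let $\eps>0$. For $y\in\Gamma$, put $Z_y=\{p\in Q_y:\Gamma\kappa_ya(p)\in V\}$. If $r$ is sufficiently large, then at most $e^{\eps r/2}$ elements $y$ satisfy
$$\frac r{11}\leqslant d_1(y),d_2(y)\leqslant r\qquad\text{and}\qquad\operatorname{area}Z_y<\frac\eps5\,m(V)\operatorname{area}Q_y.$$
\end{prop}

\begin{proof}
Suppose that this fails along a sequence $r\to\infty$. For each such $r$ there is a set $S$ of at least $e^{\eps r/2}/(r+1)^2$ of these elements on which the integer parts $n_1,n_2$ of $d_1,d_2$ are constant. Choose $y\in S$ and $p\in[0,1]^2$ independently and uniformly at random, and put $f=\kappa_ya(p)$. Let $\mu_r$ be the average of the laws of $\Gamma f\alpha^i\beta^j$ over $0\leqslant i<n_1$ and $0\leqslant j<n_2$. Along a subsequence, $\mu_r$ converges to a probability measure $\mu$. Since $n_1,n_2\to\infty$ and $V$ is open, $\mu$ is $A$-invariant and
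\begin{equation}\label{small}
\mu(V)\leqslant\frac\eps5\,m(V).
\end{equation}

We bound the entropy of $\mu$ from below, as in Misiurewicz's proof of the variational principle \cite{Mis}. Choose a relatively compact neighbourhood $O$ of $1$ in $G$ so small that, for every $\zeta\in\Gamma\backslash G$, the map $o\mapsto\zeta o$ is injective on the union of $O$ and its conjugates by $\alpha^{\pm1}$ and $\beta^{\pm1}$. Let $\mathcal P$ be a finite partition of $\Gamma\backslash G$ with $\mu$-null boundaries such that any two points of an atom differ by an element of $O$. Consider the $n_1\times n_2$ array whose $(i,j)$-entry is the atom containing $\Gamma f\alpha^i\beta^j$. Let $\mathrm{Row}_j$ be the part with $j$ fixed, and $\mathrm{Col}_i$ the part with $i$ fixed.

We claim that any one row together with any one column determines $y$ up to $C$ choices. Suppose that $f$ and $f'$, coming from $y$ and $y'$, give the same row and column. At the site $(i,j)$ where these cross, there is $\gamma\in\Gamma$ with
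$$\gamma f'\alpha^i\beta^j\in f\alpha^i\beta^jO.$$
By the choice of $O$, the same $\gamma$ works at each adjacent site of the row or column, and so at all their sites. The first coordinates at the two ends of the row show that $d_1(\gamma)$ and $d_1(y^{-1}\gamma y')$ are at most $C$. The two ends of the column give the same bounds for $d_2$. Hence $\gamma$ and $y^{-1}\gamma y'$ lie in a fixed finite set, which proves the claim.

In terms of Shannon entropy, the claim gives
$$\log\#S-C\leqslant H(\mathrm{Row}_j)+H(\mathrm{Col}_i)\qquad\text{for all }i,j.$$
Fix $N$, and let $\mathcal P_\alpha^N$ and $\mathcal P_\beta^N$ be the joins of $N$ consecutive translates of $\mathcal P$ under $\alpha$ and $\beta$, respectively. Cut the rows and columns into blocks of length $N$, and average over the $N$ possible offsets and over $i$ and $j$. Subadditivity and concavity of entropy yield
$$\log\#S-C\leqslant\frac{n_1}NH_{\mu_r}(\mathcal P_\alpha^N)+\frac{n_2}NH_{\mu_r}(\mathcal P_\beta^N)+4N\log\#\mathcal P.$$
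Divide by $r$ and use $n_1,n_2\leqslant r$. Letting first $r$ and then $N$ tend to infinity, we obtain $h_\mu(\alpha)+h_\mu(\beta)\geqslant\eps/2$.

The entropy of $\mu$ is the average of the entropies of its $A$-ergodic components. By Proposition \ref{rigid}, the component $m$ therefore has weight at least $\eps/4$. This contradicts \eqref{small}.
\end{proof}

We use diffuseness through the following observation of Linnell--Witte Morris \cite{LWM}, whose short proof we recall.

\begin{lem}
If $\Gamma$ contains no ravel, then the set $\Gamma$ has a total order $<$ such that, for all $y\in\Gamma$ and $\gamma\neq1$, we have $\gamma y>y$ or $\gamma^{-1}y>y$.
\end{lem}

\begin{proof}
A non-empty finite set $X\subseteq\Gamma$ has a point $x$ such that no $\gamma\neq1$ satisfies $\gamma x,\gamma^{-1}x\in X$. Declare $x$ to be the largest point, remove it, and repeat. The resulting order on $X$ has the required property whenever $y$, $\gamma y$ and $\gamma^{-1}y$ all lie in $X$. Now exhaust $\Gamma$ by finite sets and pass to a limit of these orders.
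\end{proof}

Suppose that $\Gamma$ carries such an order. Choosing the signs one at a time, from right to left, we see that for $k\geqslant 1$, any $\gamma_1,\dots,\gamma_k\neq1$ and any $y$,
\begin{equation}\label{up}
\gamma_1^{\sigma_1}\cdots\gamma_k^{\sigma_k}y>y\quad\text{for some choice of signs.}
\end{equation}
Call $U\subseteq\Gamma$ an \emph{upper set} if $y\in U$ and $z>y$ imply $z\in U$. Let $N_U(r)$ be the number of $y\in U$ with $\ell(y)\leqslant r$.

\begin{prop}\label{descent}
Suppose that $\Gamma$ is ordered as in the lemma, and let $M\geqslant3$. There are $c>0$ and $C_2\geqslant1$ such that the following holds for every $\eps\in(0,1)$ and all $r\geqslant r_0(\eps)$, with $k=\lfloor c\eps r\rfloor\geqslant 1$. If $U$ is an upper set and $N_U(r)\geqslant e^{\eps r}$, then
$$N_U(r-Mk)\geqslant(\eps/C_2)^{2k}\,N_U(r).$$
\end{prop}

It will be essential that $c$ and $C_2$ do not depend on $\eps$.

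\begin{proof}
We start with the $N_U(r)$ elements $y\in U$ of length $\ell(y)\leqslant r$ and first make their rectangles large in both directions. By cocompactness, there is $w\in\Gamma$ with $d_1(w)\leqslant C$ and $|d_2(w)-r/5|\leqslant C$. If $d_2(y)<r/10$, replace $y$ by one of $w^{\pm1}y$ that is larger than $y$. This changes $d_1$ by at most $C$ and puts $d_2$ between $r/10-C$ and $3r/10+C$. Since $d_1(y)\leqslant2r/3$ and $\frac23+\frac3{10}<1$, the new element has length at most $r+C$. Now do the same with the factors interchanged. The combined operation is at most $9$-to-$1$. For large $r$ we obtain at least $N_U(r)/9$ elements $y\in U$ with
$$\ell(y)\leqslant r+C\qquad\text{and}\qquad r/11\leqslant d_1(y),d_2(y)\leqslant r.$$

We may assume that at least half of them satisfy $d_1(y)\geqslant d_2(y)$. The other case is symmetric, and we take constants that serve for both. Let $V$, $W$ and $C_1$ be given by Proposition \ref{short}, and discard the elements counted in Proposition \ref{few}. Since $N_U(r)\geqslant e^{\eps r}$, at least $N_U(r)/20$ elements remain when $r$ is large.

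Let $y$ be one of them, and write $d_i=d_i(y)$. By Fubini's theorem, some line of slope $1$ meets $Z_y$ in a set whose projection to the first axis has measure at least
$$\frac\eps5\,m(V)\,\frac{d_1d_2}{d_1+d_2}\geqslant\frac{\eps\,m(V)\,r}{110}.$$
A maximal $W$-separated subset of this projection has at least $\eps\,m(V)r/(220W)$ points. Put
$$c=\min\Bigl\{\frac{m(V)}{220W},\ \frac1{5(M+2C_1)}\Bigr\}.$$
Then Proposition \ref{short} applies to $y$ with $k=\lfloor c\eps r\rfloor$. By \eqref{up}, one of the resulting modifications $z$ lies in $U$.

For large $r$, the first two inequalities in \eqref{gain} show that $\frac32d_1(z)$ and $|z|$ are at most $r-Mk$. Since $d_2(y)\leqslant(r+C)/2$, the third one gives
$$\tfrac32d_2(z)\leqslant\tfrac34(r+C)+\tfrac32C_1k\leqslant r-Mk.$$
Hence $\ell(z)\leqslant r-Mk$. Each $z$ comes from at most $(C_1r/k)^{2k}\leqslant(2C_1/(c\eps))^{2k}$ elements $y$. The assertion follows with $C_2=10C_1/c$.
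\end{proof}

\begin{proof}[Proof of the theorem]
(1) A subgroup of finite index in $\Gamma$ is again an irreducible cocompact lattice. It is therefore enough to find a ravel in $\Gamma$. Suppose that there is none, and order $\Gamma$ as in the lemma.

Take $L$ and $W_0$ from Proposition \ref{free}, put $M=2L+1$, and take $C_2$ from Proposition \ref{descent}. Define
$$\lambda=3+2\log(3W_0C_2)\qquad\text{and}\qquad\eps=\frac{e^{-\lambda L-1}}{3W_0}.$$
These constants satisfy
\begin{equation}\label{constants}
\lambda M-2\log(C_2/\eps)=1.
\end{equation}

Let $R_0$ be large, and let $U$ consist of the elements that are larger than every element of the finite set $\{y\in\Gamma:\ell(y)\leqslant R_0\}$. This is an upper set, and it is non-empty by \eqref{up}. Choose $x\in U$ of minimal length $R=\ell(x)$, so that $R>R_0$. For $r\geqslant R$, put
$$\Phi(r)=\log N_U(r)-\lambda(r-R).$$
The function $N_U$ is a right-continuous step function with $N_U(r)\leqslant Ce^{2r}$. Since $\lambda>2$, the function $\Phi$ attains its maximum at some $r_*\geqslant R$.

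Apply Proposition \ref{free} to $x$. Let $n=\lfloor R/(2W_0)\rfloor$ and $k_0=\lfloor ne^{-\lambda L-1}\rfloor$. As $R_0$ is large, $k_0\geqslant\eps R$. By \eqref{up}, every $k_0$-element subset of $\{\gamma_1,\dots,\gamma_n\}$ yields a modification of $x$ that lies in $U$. Different subsets yield different elements, because the $\gamma_j$ form a free basis. Therefore
$$N_U(R+Lk_0)\geqslant\binom n{k_0}\geqslant(n/k_0)^{k_0}\geqslant e^{(\lambda L+1)k_0}.$$
This shows that $\Phi(r_*)\geqslant k_0\geqslant\eps R$, and consequently
$$\log N_U(r_*)\geqslant\eps R+\lambda(r_*-R)\geqslant\eps r_*.$$
We may assume that $R_0\geqslant r_0(\eps)$. Proposition \ref{descent} then provides $k\geqslant1$ with $N_U(r_*-Mk)\geqslant(\eps/C_2)^{2k}N_U(r_*)>0$. In particular $r_*-Mk\geqslant R$, and \eqref{constants} gives
$$\Phi(r_*-Mk)\geqslant\Phi(r_*)+k.$$
This contradicts the choice of $r_*$.

(2) Consider the quadratic form
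$$q=x_1^2+x_2^2-3x_3^2-21x_4^2,$$
which has signature $(2,2)$. In an integral zero of $q$, reduction modulo $3$ shows first that $3$ divides $x_1$ and $x_2$, and then that it divides $x_3$ and $x_4$. Thus $q$ is anisotropic over $\Q$, and $\SO(q,\Z)$ is a cocompact lattice in $\SO(2,2)$ by \cite{BHC}. The discriminant $63$ is not a square, so $\mathrm{Spin}(q)$ is the restriction of scalars of a form of $\SL_2$ over $\Q(\sqrt7)$. It is almost $\Q$-simple, and the lattice is irreducible.

The identity component of $\SO(2,2)$ modulo its centre is $G$. Hence some torsion-free subgroup $\Lambda$ of finite index in $\SO(q,\Z)$ is isomorphic to an irreducible cocompact lattice in $G$. We have $\Lambda\leqslant\SL_4(\Z)\leqslant\SL_n(\Z)$. A subgroup of finite index in $\SL_n(\Z)$ meets $\Lambda$ in a subgroup of finite index, which contains a ravel by (1).
\end{proof}

\end{document}
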